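\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand\RR{{\mathbb R}}
\newcommand\CC{{\mathbb C}}
\newcommand\FF{{\mathbb F}}
\newcommand\EE{{\mathbb E}}
\newcommand\PP{{\mathbb P}}
\newcommand\one{{\mathbf 1}}
\newcommand\eps{\varepsilon}
\newcommand\tB{\widetilde B}
\newcommand\re{\operatorname{Re}}
\newcommand\ran{\operatorname{ran}}
\newcommand\diag{\operatorname{diag}}

\title{The hard edge of a random minor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Choose at random a square submatrix of the discrete Fourier matrix, or of any real Hadamard matrix, of size proportional to the whole. We prove that it is invertible with probability tending to one, and that its smallest squared singular values, once rescaled, converge to the eigenvalues of the random diffusion generator of Ram\'{\i}rez and Rider. This follows from a universality theorem for random principal minors of any deterministic orthogonal projection that is nearly flat and has a spectral gap. The only randomness is the choice of one subset of the indices. The speed and scale measures of the diffusion are also recovered from the minor, by tridiagonalization.
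\end{abstract}

\section{Introduction}

The question of how close a random square matrix comes to being singular goes back to the beginnings of numerical linear algebra. For Gaussian matrices Edelman \cite{Ed} found the limit law of the least singular value. The full collection of small singular values, known as the hard edge, was described by Ram\'{\i}rez and Rider \cite{RR}, who proved a conjecture of Edelman and Sutton \cite{ES}. Given a Brownian motion $b$, set
$$
 \mathfrak m(dx)=e^{-(a+1)x-\frac{2}{\sqrt\beta}b(x)}dx,\qquad
 \mathfrak s(dx)=e^{ax+\frac{2}{\sqrt\beta}b(x)}dx .
$$
Let $\mathfrak G_{\beta,a}$ be the operator on $L^2(\RR_+,\mathfrak m)$ whose inverse has kernel $\mathfrak s[0,x\wedge y]$. Then $-\mathfrak G_{\beta,a}$ generates the diffusion with speed $\mathfrak m$ and scale $\mathfrak s$, killed at the origin. Denote the eigenvalues of $\mathfrak G_{\beta,a}$ by $0<\Lambda_0(\beta,a)<\Lambda_1(\beta,a)<\cdots$. Throughout, $\FF=\RR$ when $\beta=1$ and $\FF=\CC$ when $\beta=2$, and a standard Gaussian in $\FF$ has mean square one.

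\medskip\noindent
{\bf Theorem} ({\em Theorem 1 of} \cite{RR}, {\em at} $\beta=1,2$). {\em If $G$ is an $s\times(s+a)$ matrix of independent standard Gaussians in $\FF$, then as $s\to\infty$ the smallest eigenvalues of $sGG^*$ converge jointly in law to $\Lambda_0(\beta,a),\Lambda_1(\beta,a),\dots$.}
\medskip

One would like to know which other matrices obey this law. Tao and Vu \cite{TV} proved it for independent entries with enough moments, and \cite{CL} reaches sparse matrices. It also governs the Jacobi ensembles \cite{HM}, and hence the minors of Haar unitary matrices. For independent rows with dependent coordinates, local laws and soft edge limits have recently been derived from strong concentration of quadratic forms \cite{BX,FMPW,ChL}.

Many matrices met in information theory and numerical analysis are of another kind. The matrix is fixed, and chance decides only which rows and columns survive. The model case is the interpolation of a trigonometric polynomial with $n$ prescribed frequencies from its values at $n$ random points of $\mathbb Z/N\mathbb Z$, with $n$ proportional to $N$. Here $N$ random bits determine $n^2$ entries, and the concentration hypotheses just mentioned fail. The empirical spectral distribution of such minors is known to agree with that of the Jacobi ensemble: see \cite{TCSV,Fa} for the Fourier matrix, \cite{AF} for Hadamard matrices, and \cite{MMP,Ku} for deterministic frames. The experiments of Haikin, Zamir and Gavish \cite{HZG} indicate a much finer agreement. At the hard edge this leads to the following.

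\medskip\noindent
{\bf Question.} {\em Do the smallest singular values of a random square minor of a fixed flat matrix follow the Gaussian law?}
\medskip

We are not aware of an earlier limit law for individual eigenvalues in any of these models, or even of a polynomial lower bound on the least singular value of a random square Fourier minor. Our main result answers the question under deterministic hypotheses that are easy to check.

Let $P$ be an $N\times N$ orthogonal projection of rank $n$, in other words the Gram matrix of a Parseval frame, and put $\gamma=n/N$. Define Hermitian matrices with zero diagonal by
\begin{equation}\label{defB}
 B_{ij}=|P_{ij}|^2,\qquad \tB_{ij}=P_{ij}^2\qquad(i\ne j).
\end{equation}
Write $\mu_1\ge\mu_2\ge\cdots$ for the eigenvalues of a Hermitian matrix. For a constant $c>0$ we assume:
\begin{enumerate}
\item[(H1)] $c\le\gamma\le1-c$ and $\max_{i,j}|P_{ij}-\gamma\delta_{ij}|\le N^{-c}$.
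\item[(H2)] $\mu_2(B)\le(1-c)\gamma(1-\gamma)$.
\item[(H3)] Either $P$ is real, and then $\beta=1$; or $\mu_1(\tB)\le(1-c)\gamma(1-\gamma)$, and then $\beta=2$.
\end{enumerate}
The rows of $B$ sum to $\gamma(1-\gamma)+o(1)$, so (H2) asks that the random walk with weights $|P_{ij}|^2$ have a spectral gap.

\begin{theorem}\label{main}
Let $P$ run through any sequence of projections satisfying {\rm(H1)--(H3)} with fixed $c$ and $\beta$, and $N\to\infty$. Fix an integer $a\ge0$, and let $S$ be a uniformly random subset of $\{1,\dots,N\}$ of size $n-a$, or of size $n+a$. With probability tending to one, the principal submatrix $P_S$ has rank $\min(n,|S|)$. Its nonzero eigenvalues $\lambda_0\le\lambda_1\le\cdots$ satisfy
$$
 n(N-n)\,(\lambda_0,\dots,\lambda_k)\Rightarrow(\Lambda_0(\beta,a),\dots,\Lambda_k(\beta,a))
$$
for every fixed $k$.
\end{theorem}

\noindent{\em Remark.} Each hypothesis excludes an actual obstruction. Take $a=0$. If two columns of $P$ coincide, $P_S$ is singular with probability at least $\gamma^2-o(1)$. If $P$ splits into two equal blocks, $P_S$ is singular unless $S$ meets them equally, which has probability $O(N^{-1/2})$. Finally, conjugating a real $P$ by diagonal phases makes it complex without changing the spectrum of any minor.
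\medskip

The classical flat matrices are all covered.

\begin{theorem}\label{examples}
Fix $c>0$ and an integer $a\ge0$, and let $N\to\infty$ with $c\le n/N\le1-c$.

{\rm(i)} Let $H$ be an $N\times N$ unitary matrix with $|H_{ij}|^2=1/N$. Suppose that $H$ is real $(\beta=1)$, or that the matrix $(H_{ij}^2)$ has norm at most $1-c$ $(\beta=2)$. The discrete Fourier matrix is of the second type. The singular values $\sigma_0\le\sigma_1\le\cdots$ of a uniformly random $(n+a)\times n$ submatrix of $H$ satisfy $n(N-n)\sigma_k^2\Rightarrow\Lambda_k(\beta,a)$, jointly in finitely many $k$.

{\rm(ii)} Theorem \ref{main} applies with $\beta=1$ to every real equiangular tight frame. For prime $N$ it applies to the projection onto the functions on $\mathbb Z/N\mathbb Z$ whose frequencies are nonzero quadratic residues, with $\beta=1$ if $N\equiv1$ and $\beta=2$ if $N\equiv3\pmod 4$.
\end{theorem}

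For square minors, Edelman's formulas now give
$$
 \PP\Bigl(\sqrt{n(N-n)}\,\sigma_0>t\Bigr)\to
 \begin{cases} e^{-t^2}&\text{for the Fourier matrix,}\\ e^{-t^2/2-t}&\text{for real Hadamard matrices.}\end{cases}
$$

\subsection*{The diffusion}

In \cite{RR} the measures $\mathfrak m$ and $\mathfrak s$ arise from the bidiagonal form of a Gaussian matrix, whose entries are independent. The bidiagonal form of a minor has no such independence, but it produces the same measures.

Take $|S|=m=n-a$ and a uniform index $i\in S$. Tridiagonalize $(N-n)P_S$ on the cyclic subspace of $e_i$, starting from $e_i$. The result is $\mathcal L\mathcal L^T$ with $\mathcal L$ lower bidiagonal, having positive entries $x_1,\dots,x_{m'}$ on the diagonal and $z_1,\dots,z_{m'-1}$ below it. Put $\pi_k=\prod_{j<k}(x_j/z_j)^2$ for $k\le m'$ and $\pi_{m'+1}=\infty$, and define
$$
 \Sigma_N(t)=\frac1m\sum_k\pi_k\,\one\Bigl\{\sum_{j<k}\frac1{x_j^2\pi_j}\le t\Bigr\},\qquad t\ge0 .
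$$
The continuum counterpart is the scale as a function of the speed: $\Sigma(\mathfrak m[0,x])=\mathfrak s[0,x]$, with $\Sigma=\infty$ from $\mathfrak m[0,\infty)$ onward.

\begin{theorem}\label{diffusion}
Under the hypotheses of Theorem \ref{main}, $\Sigma_N\Rightarrow\Sigma$ in the space of nondecreasing $[0,\infty]$-valued functions, with the topology of convergence at continuity points.
\end{theorem}

Theorems \ref{main}, \ref{examples} and \ref{diffusion} are proved in Sections 2, 3 and 4. We do not treat the bulk or the soft edge of these minors.

\section{Convergence of the smallest eigenvalues}

We reveal $S$ one index at a time and follow the space of vectors in $\ran P$ that vanish on the indices seen so far. The central observation is that, once this space is fairly small, each new constraint cuts it almost as a uniformly random hyperplane would. The error is \emph{relative} when tested on nonnegative polynomials. A small deviation from Gaussian statistics therefore stays small, and in the end every vector of the space has Gaussian coordinates.

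The last step, sampling the dual basis, is the idea of Tao and Vu \cite{TV}. Our a priori bounds are related in spirit to the martingale proofs of local laws \cite{vSW,YY} and to the equation for squared resolvent entries in \cite{EKYY}. A spectral gap criterion for random matrix statistics was proposed, for quantum graphs, by Tanner \cite{Ta}.

\subsection*{Outline}

Draw $y_n,y_{n-1},\dots,y_1$ from $\{1,\dots,N\}$ without replacement. At \emph{level} $r$, for $0\le r\le n$, set
$$
 S_r=\{y_n,\dots,y_{r+1}\},\quad U_r=S_r^c,\quad M_r=|U_r|=N-n+r,\quad d_r=r/M_r .
$$
For a set $S$ let $V(S)=\{v\in\ran P: v|_S=0\}\subset\FF^N$. Put $V_r=V(S_r)$, and let $K_r$ be the orthogonal projection onto $V_r$, viewed as a matrix indexed by $U_r$. Thus $K_n=P$. If $(K_r)_{yy}>0$ for $y=y_r$, the dimension drops by one and
\begin{equation}\label{schur}
 K_{r-1}=K_r-\frac{K_re_ye_y^*K_r}{(K_r)_{yy}} .
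\end{equation}
Form $B_r$ and $\tB_r$ from $K_r$ as in (\ref{defB}). We omit the subscript $r$ when the level is fixed. The symbol $\EE_r$ denotes expectation given $y_n,\dots,y_{r+1}$, and $J$ is the matrix of all ones. Let $\kappa=c^2\le1/4$, and let $g_j$ be the $2j$-th absolute moment of a standard Gaussian in $\FF$, so that $g_2=1+2/\beta$. An event is \emph{negligible} if its probability is smaller than every power of $1/N$. Constants $C$ may depend on $c$ and on other fixed parameters, but not on $N$ or $r$.

The first lemma gives the a priori control.

\begin{lemma}\label{flat}
Fix $0<\delta<\kappa$. Outside a negligible event, at every level $N^\delta\le r\le N^\kappa$ we have $\dim V_r=r$ and, for all $i,j\in U$,
\begin{align}
 |K_{ij}-d\delta_{ij}|&\le d\,r^{-0.49},\label{f1}\\
 \|B-d(1-d)J/M\|&\le Cd\,r^{-1/7},\label{f2}\\
 \sum_{l\ne i}|K_{il}|^4&\le(g_2+Cr^{-1/7})\,d^3/r .\label{f3}
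\end{align}
\end{lemma}

These errors deteriorate as $r$ decreases. The next lemma replaces them by a power of $N$. Define
$$
 \Phi_j(v)=M_0^{\,j-1}\sum_{l=1}^N|v(l)|^{2j}.
$$

\begin{lemma}\label{gauss}
Fix an integer $L\ge1$ and put $r_0=\lceil N^{\kappa/(30L)}\rceil$. With probability tending to one,
$$
 |\Phi_j(v)-g_j|\le N^{-\kappa/8}\quad\text{for all unit }v\in V_{r_0}\text{ and all }1\le j\le L .
$$
\end{lemma}

For the third lemma take $S=S_a$, of size $m=n-a$. The vectors $X_y=\sqrt{M_0}\,Pe_y$, $y\in S$, have Gram matrix $M_0P_S$. When they are independent, let $R_i$, $i\in S$, be the dual basis of their span. When $\dim V_s=s$, choose an orthonormal basis $v_1,\dots,v_s$ of $V_s$ depending only on $S_s$, and let $Z_s$ be the $s\times s$ matrix with rows
$$
 \vartheta_t\sqrt{M_0}\,\bigl(v_1(y_t),\dots,v_s(y_t)\bigr),\qquad t=s,s-1,\dots,1 .
$$
Here the $\vartheta_t$ are auxiliary independent uniform signs ($\beta=1$) or phases ($\beta=2$).

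\begin{lemma}\label{dual}
With probability tending to one, $\dim V_r=r$ for all $0\le r\le n$. For fixed $s$, $Z_s$ converges in law to a matrix of independent standard Gaussians. Moreover, for every $\alpha>0$,
\begin{equation}\label{ui}
 \lim_{\tau\to\infty}\limsup_{N\to\infty}\PP\Bigl(\frac1m\sum_{i\in S}|R_i|^2\,\one\{|R_i|^2>\tau\}>\alpha\Bigr)=0 .
\end{equation}
\end{lemma}

The main theorem follows quickly.

\begin{proof}[Proof of Theorem \ref{main}]
The assertion on the rank is the first statement of Lemma \ref{dual}. Suppose first that $S=S_a$. Let $S'=S\setminus S_{s+a}$ consist of the last $s$ indices drawn, and put
$$
 T=\frac1m\sum_{i\in S}R_iR_i^*,\qquad T_s=\frac1s\sum_{i\in S'}R_iR_i^* .
$$
Given $S$, the set $S'$ is a uniform $s$-subset of it. Split both sums according to whether $|R_i|^2\le\tau$. A variance computation in Hilbert--Schmidt norm for the bounded part gives
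$$
 \EE\bigl[\|T-T_s\|\bigm|S\bigr]\le\frac{\tau}{\sqrt s}+\frac2m\sum_{i\in S}|R_i|^2\one\{|R_i|^2>\tau\}.
$$
By (\ref{ui}), for every $\alpha>0$,
\begin{equation}\label{sample}
 \lim_{s\to\infty}\limsup_{N\to\infty}\PP(\|T-T_s\|>\alpha)=0 .
\end{equation}

The nonzero eigenvalues of $T$ are the numbers $(mM_0\lambda_k)^{-1}$. For $i\in S'$, the vector $R_i$ is orthogonal to $X_y$ for all $y\in S_{s+a}$, and so lies in $V_{s+a}$. These $s$ vectors are therefore the dual basis of $K_{s+a}X_y$, $y\in S'$. Up to conjugation by diagonal phases, the Gram matrix of the latter family is $ZZ^*$, where $Z$ consists of the first $s$ rows of $Z_{s+a}$. Hence the nonzero eigenvalues of $T_s$ are those of $(sZZ^*)^{-1}$.

As $N\to\infty$, $Z$ becomes an $s\times(s+a)$ Gaussian matrix. If then $s\to\infty$, the top eigenvalues of $(sZZ^*)^{-1}$ converge to the $1/\Lambda_k(\beta,a)$ by the theorem of \cite{RR}. Weyl's inequality and (\ref{sample}) transfer this limit to $T$. Since $m/n\to1$, the case $|S|=n-a$ is proved.

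If $|S|=n+a$, pass to $I-P$. It satisfies the same hypotheses, has rank $N-n$, and $|S^c|=N-n-a$. Let $W$ be the block of $P$ with rows in $S^c$ and columns in $S$. From $P^2=P$ we get $W^*W=P_S-P_S^2$ and $WP_S=(I-P)_{S^c}W$. Thus $W$ injects each eigenspace of $P_S$ with eigenvalue in $(0,1)$ into the corresponding eigenspace of $(I-P)_{S^c}$. By symmetry the two matrices have the same spectrum in $(0,1)$, with multiplicities, and the first case applies.
\end{proof}

\subsection*{Estimates}

We prove the three lemmas in reverse order, each time granting the earlier ones.

\begin{proof}[Proof of Lemma \ref{dual}]
Take $L=8$ in Lemma \ref{gauss}. Work on the event that its conclusion holds and $\dim V_{r_0}=r_0$. Put $D_r=M_0(K_r)_{y_ry_r}$. Suppose $r\le r_0$ and $\dim V_r=r$, and let $\xi$ be a standard Gaussian vector in $V_r$. We compute the mean of $\Phi_j(\xi)$ once coordinatewise and once by homogeneity:
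$$
 g_j\frac{M_r}{M_0}\,\EE_rD_r^j=\bigl(g_j+O(N^{-\kappa/8})\bigr)\EE|\xi|^{2j},\qquad j\le8 .
$$
It follows that $\EE_r(D_r-r)^8\le Cr^4+Cr^8N^{-\kappa/8}\le Cr^4$. So $D_r<r-r^{3/4}$ has conditional probability at most $Cr^{-2}$. Consequently, with probability at least $1-C/s-o(1)$,
\begin{equation}\label{pivots}
 D_r\ge r-r^{3/4}\qquad\text{for all }s<r\le r_0,
\end{equation}
and in particular $\dim V_s=s$.

Now fix $s$ and use Lemma \ref{gauss} for every $L$. On $\{\dim V_s=s\}$, consider the conditional law of the first row of $Z_s$. Its marginal along any unit vector is invariant under signs or phases, and its even absolute moments tend to $g_1,g_2,\dots$ in probability. By the method of moments and the Cram\'er--Wold device, this conditional law tends in probability to the standard Gaussian law on $\FF^s$. Sampling $s$ indices with or without replacement differs by $O(s^2/N)$ in total variation. So the conditional law of $Z_s$ tends to that of a Gaussian matrix, which is invertible. Therefore $\limsup\PP(V_0\ne\{0\})\le C/s$ for every $s$. As the dimension drops by at most one at each step, the first two statements follow.

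For (\ref{ui}), let $R_i^{(r)}$ be the dual basis of $X_y$, $y\in S_r$, and put $\rho_i(r)=|R_i^{(r)}|^2$. Adding $y=y_r$ changes $R_i^{(r)}$ by the multiple of $K_rX_y$ that makes it orthogonal to $X_y$. This correction is orthogonal to $R_i^{(r)}$, whence
\begin{equation}\label{growth}
 \rho_i(r-1)=\rho_i(r)\Bigl(1+\frac{\chi}{D_r}\Bigr),\qquad
 \chi=\frac{M_0|R_i^{(r)}(y_r)|^2}{\rho_i(r)},\qquad \EE_r\chi\le1 .
\end{equation}

We start the recursion at level $r_0-1$. For $i=y_t$ with $t\ge r_0$, the set $S_{r_0-1}\setminus\{i\}$ has the law of $S_{r_0}$. Also $1/\rho_i(r_0-1)$ is $M_0$ times the $(i,i)$ entry of the projection onto $V^i=V(S_{r_0-1}\setminus\{i\})$. By (\ref{f1}) and a union bound, outside a negligible event,
\begin{equation}\label{start}
 \rho_i(r_0-1)\le2/r_0\qquad\text{for all }i\in S_{r_0-1}.
\end{equation}
Call $i$ \emph{good} if $\Phi_2\le4$ on the unit sphere of $V^i$. This is decided at level $r_0-1$, and by Lemma \ref{gauss} it has probability $1-o(1)$, the same for each $t$. All later $R_i^{(r)}$ lie in $V^i$. So $\EE_r\chi^2\le4$ in (\ref{growth}) when $i$ is good.

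Set $b_r=r-r^{3/4}$ for $r>s$ and $b_r=b_*$ for $r\le s$. Let $\mathcal E$ be the event that (\ref{start}) holds and $D_r\ge b_r$ for $a<r<r_0$. By (\ref{pivots}) and the Gaussian limit of $Z_s$, we can make $\liminf\PP(\mathcal E)$ as close to one as we wish by taking $s$ large and then $b_*>0$ small. With constants depending on these choices,
$$
 \prod_{r<r_0}(1+b_r^{-1})\le Cr_0,\qquad\prod_{r<r_0}(1+2b_r^{-1}+4b_r^{-2})\le Cr_0^2 .
$$
Iterating (\ref{growth}) gives
$$
 \EE[\rho_i(a);\,\mathcal E,\ i\text{ not good}]=o(1),\qquad \EE[\rho_i(a)^2;\,\mathcal E,\ i\text{ good}]\le C .
$$
Thus $\EE[\rho_i(a);\,\mathcal E,\ \rho_i(a)>\tau]\le C/\tau+o(1)$.

There remain the indices $i=y_t$ with $a<t<r_0$. Such an index enters with $\rho_i(t-1)=1/D_t\le1/b_t$ on $\mathcal E$, so the same iteration gives $\EE[\rho_i(a);\mathcal E]\le C$. Together they contribute $O(r_0/m)$ to the mean of the average in (\ref{ui}). Markov's inequality concludes the proof.
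\end{proof}

Lemma \ref{gauss} uses the following classical facts about projective space; see \cite{DGS}.

\begin{proposition}\label{harmonic}
Let $r\ge3$, and let $\mathcal P_k$ be the space of functions on the unit sphere of $\FF^r$ given by homogeneous polynomials of degree $k$ in the entries of $vv^*$. With respect to the uniform probability measure, $\mathcal P_k=\mathcal H_0\oplus\dots\oplus\mathcal H_k$, an orthogonal sum of inequivalent irreducible spaces with $\dim\mathcal H_\ell\le\dim\mathcal P_\ell\le r^{2\ell}$. The reproducing kernel of $\mathcal H_\ell$ is $(\dim\mathcal H_\ell)\,G_\ell(|\langle v,w\rangle|^2)$, where
$$
 G_\ell(t)=(-1)^\ell\frac{(\beta/2)_\ell}{(\beta(r-1)/2)_\ell}\;{}_2F_1\Bigl(-\ell,\ \ell+\frac{\beta r}2-1;\ \frac\beta2;\ t\Bigr),\qquad G_\ell(1)=1 .
$$
The mean of $\phi\in\mathcal H_\ell$ over the unit sphere of $w^\perp$ is $G_\ell(0)\phi(w)$.
\end{proposition}

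From the formula, $|G_\ell(t)|\le C_\ell(t+1/r)^\ell$ on $[0,1]$, and
\begin{equation}\label{G12}
 G_1(t)=\frac{rt-1}{r-1},\qquad G_2(t)=t^2-\frac{2g_2t}{r}+\frac{g_2}{r^2}+O\Bigl(\frac{(t+1/r)^2}{r}\Bigr).
\end{equation}
We also need, for $F\in\mathcal P_k$,
\begin{equation}\label{norms}
 \|F\|_2\le C_k\|F\|_1,\qquad\|F\|_\infty\le r^k\|F\|_2 .
\end{equation}
The first bound follows by homogeneity from the dimension-free equivalence of moments of Gaussian polynomials \cite[Chapter 5]{Ja}. The second follows from the reproducing kernel.

\begin{proof}[Proof of Lemma \ref{gauss}]
Apply Lemma \ref{flat} with $\delta=\kappa/(30L)$, and put $r_1=\lfloor N^\kappa\rfloor$. For $r_0\le r\le r_1$, let $\mathcal G_r$ be the event that its conclusions hold at the levels $r_1,\dots,r$. On $\mathcal G_r$ we have $V_{r-1}=V_r\cap w_{y_r}^\perp$, with unit vectors $w_y=Ke_y/\sqrt{K_{yy}}$. For independent uniform $y,y'\in U$ put
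$$
 t=|\langle w_y,w_{y'}\rangle|^2=\frac{|K_{yy'}|^2}{K_{yy}K_{y'y'}},\qquad W_\ell=\EE_{y,y'}G_\ell(t)\ge0 .
$$
We first show that on $\mathcal G_r$,
\begin{equation}\label{design}
 W_\ell\le C_\ell\,r^{-2.1}\qquad(\ell\ge1).
\end{equation}

The event $y=y'$ has probability $1/M=O(r^{-4})$. Off this event $t\le2r^{-0.98}$ by (\ref{f1}), which settles $\ell\ge3$.

For $\ell=1$, write $d/K_{yy}=1+\omega_y$. Since $K^2=K$ and $\sum_y\omega_yK_{yy}=0$,
$$
 r^2\,\EE t=r+\sum_{y,y'}\omega_y|K_{yy'}|^2\omega_{y'} .
$$
The last sum is nonnegative by the Schur product theorem. From (\ref{f1}) and $\operatorname{tr}K=Md$ we have $|\omega_y|\le2r^{-0.49}$ and $\sum_y\omega_y=O(Mr^{-0.98})$. By (\ref{f2}), and since $d=O(r^{-3})$, the sum is at most $CdM(r^{-1.96}+r^{-1/7-0.98})$. Hence $0\le r\EE t-1\le Cr^{-1.1}$, which is (\ref{design}) for $\ell=1$.

For $\ell=2$, (\ref{f1}) and (\ref{f3}) give $\EE t^2\le(g_2+Cr^{-1/7})r^{-2}$. Insert this and $\EE t\ge1/r$ into (\ref{G12}). The terms of order $r^{-2}$ cancel, and (\ref{design}) follows.

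Now fix $j\le L$ and consider the nonnegative polynomial
$$
 F(v)=\bigl(\Phi_j(v)-g_j|v|^{2j}\bigr)^2 .
$$
Let $\langle F\rangle_r$ be its mean over the unit sphere of $V_r$, and expand $F=\sum_{\ell\le2j}F_\ell$ there, with $F_\ell\in\mathcal H_\ell$. By Proposition \ref{harmonic},
$$
 \EE_r\langle F\rangle_{r-1}=\langle F\rangle_r+\sum_{\ell=1}^{2j}G_\ell(0)\,\EE_yF_\ell(w_y),\qquad
 |\EE_yF_\ell(w_y)|\le\|F_\ell\|_2\,(W_\ell\dim\mathcal H_\ell)^{1/2}.
$$
Because $F\ge0$, (\ref{norms}) gives $\|F_\ell\|_2\le C\langle F\rangle_r$. Also $|G_\ell(0)|(\dim\mathcal H_\ell)^{1/2}\le C$. Therefore
$$
 \EE\bigl[\langle F\rangle_{r-1};\mathcal G_{r-1}\bigr]\le(1+Cr^{-1.05})\,\EE\bigl[\langle F\rangle_r;\mathcal G_r\bigr],
$$
and the product of these factors over all $r$ is bounded.

It remains to bound $\langle F\rangle_r$ at $r=r_1$. Let $\xi$ be a standard Gaussian vector in $V_r$. By (\ref{f1}), the covariances of the variables $\xi(l)/\sqrt d$, $l\in U$, are $\delta_{ll'}+O(r^{-0.49})$. Moreover
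$$
 \Phi_j(\xi/\sqrt r)=(1-d)^{j-1}\frac1M\sum_{l\in U}\bigl|\xi(l)/\sqrt d\bigr|^{2j}.
$$
By Wick's formula this has mean $g_j+O(r^{-0.49})$ and second moment $g_j^2+O(r^{-0.49})$. Also $|\xi/\sqrt r|^{2j}-1$ has mean square $O(1/r)$. By homogeneity and Jensen's inequality,
$$
 \langle F\rangle_{r_1}\le\EE_\xi F(\xi/\sqrt{r_1})\le CN^{-0.49\kappa}.
$$

Markov's inequality now shows that $\langle F\rangle_{r_0}\le N^{-\kappa/3}$ with probability tending to one. On that event, (\ref{norms}) gives $F\le Cr_0^{2L}N^{-\kappa/3}\le N^{-\kappa/4}$ on the whole unit sphere of $V_{r_0}$.
\end{proof}

The tool for Lemma \ref{flat} is the matrix form of Freedman's inequality.

\begin{proposition}[Tropp \cite{Tr}]\label{freedman}
Let $Y_k$ be a martingale of Hermitian matrices of order at most $N$, with $Y_0=0$ and increments of norm at most $R$. Let $Q_k$ be the sum of the conditional expectations of the squares of the first $k$ increments. Then
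$$
 \PP\bigl(\exists k:\ \|Y_k\|\ge t,\ \|Q_k\|\le\sigma^2\bigr)\le2N\exp\Bigl(-\frac{t^2}{2\sigma^2+2Rt/3}\Bigr).
$$
\end{proposition}

Write $O^*(x)$ for a quantity of norm at most $(\log N)^Cx$. Outside a negligible event, $\|Q_k\|\le\sigma^2$ then implies $Y_k=O^*(\sigma+R)$. The same holds for complex scalar martingales. We use this only polynomially many times, so the exceptional events may be discarded once and for all.

\begin{proof}[Proof of Lemma \ref{flat}]
For $N^\delta\le r\le n$ put
$$
 \varrho_r=\min(r,N^\kappa),\qquad\eps_r=\varrho_r^{-0.49},\qquad\eta_r=(r/n)^{\kappa/4}+\varrho_r^{-1/7}.
$$
Then $1/r\le\eps^2$, $d+\eps\le C\eta$ and $1-d\ge c$. Also $\eta_r\le Cr^{-1/7}$ when $r\le N^\kappa$, and
\begin{equation}\label{summable}
 \sum_r\frac1{M_r}\le C,\qquad\sum_r\frac{\eta_r^\alpha}{r}\le C_\alpha\quad(\alpha>0).
\end{equation}
Call level $r$ \emph{regular} if $\dim V_r=r$ and $|K_{ij}-d\delta_{ij}|\le d\eps$ for all $i,j\in U$. Level $n$ is regular by (H1). We show by downward induction that all levels $r\ge N^\delta$ are regular. Every martingale below is stopped at the first irregular level.

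Consider one step from a regular level $r$, and mark quantities at level $r-1$ with a prime. Write $K=D+K^\circ$, where $D$ is the diagonal part, and $K_{ii}=d(1+u_i)$. Then $|u_i|\le\eps$, $\sum_iu_i=0$ and $\|K^\circ\|\le1$. With $y=y_r$ define
$$
 p=K^\circ e_y/\sqrt{K_{yy}} .
$$
By (\ref{schur}), $K'$ is the restriction of $K-pp^*$ to $U\setminus\{y\}$. We may therefore compute increments from $K-pp^*$ on all of $U$, and restrict to the surviving indices afterwards. Regularity and $K^2=K$ give
\begin{equation}\label{rows}
 \sum_lB_{il}=K_{ii}(1-K_{ii})=d(1-d)(1+O(\eps)),\qquad\|\tB\|\le\|B\|\le2d .
\end{equation}
Since $\EE_rpp^*=M^{-1}K^\circ D^{-1}K^\circ$, they also give
\begin{equation}\label{pbounds}
 |p|\le1,\qquad|p_i|^2\le2d\eps^2,\qquad\EE_r|p_i|^2\le2/M,\qquad\|\EE_rpp^*\|\le2/r,
\end{equation}
and, for $i\ne j$,
\begin{equation}\label{pmean}
 r\,\EE_rp_i\bar p_j=(1-K_{ii}-K_{jj})K_{ij}+\Gamma_{ij},\qquad\Gamma=K^\circ(dD^{-1}-I)K^\circ .
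\end{equation}
The rows of $K^\circ$ have norm at most $\sqrt{2d}$. Hence, with $\circ$ the entrywise product and $A$ any matrix,
\begin{equation}\label{Gamma}
 |\Gamma_{ij}|\le Cd|u|_\infty,\qquad|\Gamma e_i|\le C\sqrt d\,\eps,\qquad\|A\circ\Gamma\|\le Cd\eps\|A\| .
\end{equation}
The last bound is Schur's inequality: $\|A\circ(XY^*)\|$ is at most $\|A\|$ times the product of the largest row norms of $X$ and $Y$.

We need two facts, which are proved at the end of the section.

\begin{claim}\label{gap}
If levels $n,\dots,r$ are regular, then at level $r$ we have $\|B-d(1-d)J/M\|\le Cd\eta$. When $\beta=2$, also $\|\tB\|\le Cd\eta$.
\end{claim}

\begin{claim}\label{fourth}
If levels $n,\dots,r$ are regular, then at level $r$, for all $i\in U$,
$$
 rd^{-3}\sum_{l\ne i}|K_{il}|^4\le g_2+C\eta+O^*(r\eps^3).
$$
\end{claim}

These imply (\ref{f2}) and (\ref{f3}) once regularity is known, so it remains to propagate regularity. Set $\zeta_{ij}=-(p_i\bar p_j-\EE_rp_i\bar p_j)/d'$. Claim \ref{fourth} implies $\sum_{l\neq i}|K_{il}|^4\le Cd^3/\varrho$, and so $\EE_r|p_i|^4\le Cd^2/(\varrho r)$. Thus
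$$
 |\zeta_{ij}|\le C\eps^2,\qquad\EE_r|\zeta_{ij}|^2\le\frac{C}{\varrho r}.
$$
By Proposition \ref{freedman}, the sum of the $\zeta_{ij}$ over the steps leading down to level $r$ is $O^*(\varrho_r^{-1/2})$.

For the drifts, note that $d-d'=(1-d)/(M-1)$, that $d/d'=1+(1-d)/(r-1)$, and that
$$
 r\,\EE_r|p_i|^2=\sum_y\frac{B_{iy}}{1+u_y}=d(1-d)+(1-2d)du_i-(Bu)_i+O(d\eps^2).
$$
Put $k_{ij}=K_{ij}/d$ for $i\ne j$. Using also (\ref{pmean}) and (\ref{Gamma}), we obtain for surviving indices
\begin{align}
 u_i'&=u_i+\frac{u_i}M+\frac{(Bu)_i}{rd}+O\Bigl(\frac{\eps^2}r\Bigr)+\zeta_{ii},\label{urec}\\
 k_{ij}'&=k_{ij}+\frac{k_{ij}}M+O\Bigl(\frac{|u|_\infty+\eps^2}r\Bigr)+\zeta_{ij}.\label{krec}
\end{align}

Since $\sum_iu_i=0$, we may replace $B$ in (\ref{urec}) by $B-d(1-d)J/M$. This matrix has norm at most $Cd\eta$ on $\ell^2$ by Claim \ref{gap}, and at most $Cd$ on $\ell^\infty$ by (\ref{rows}). By interpolation its norm on $\ell^q$ is at most $Cd\eta^{2/q}$. Take $q=200/\delta$.

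Suppose levels $n,\dots,r+1$ are regular. Then $\dim V_r=r$. Sum (\ref{urec}), use (H1) for the initial value, and take the $\ell^q$ norm over $U_r$:
$$
 |u^{(r)}|_q\le\sum_{s>r}\Bigl(\frac1{M_s}+\frac{C\eta_s^{2/q}}s\Bigr)|u^{(s)}|_q+O^*(N^{1/q}\varrho_r^{-1/2}).
$$
The same inequality holds at all higher levels. Since $N^{1/q}\le\varrho_r^{0.005}$, Gronwall's inequality and (\ref{summable}) yield $|u^{(s)}|_\infty=O^*(\varrho_r^{-0.495})$ for all $s\ge r$. Summing (\ref{krec}) and applying Gronwall's inequality again gives $|k^{(r)}_{ij}|=O^*(\varrho_r^{-0.495})$. Both bounds are below $\eps_r$ for large $N$, so level $r$ is regular.
\end{proof}

\begin{proof}[Proof of Claim \ref{gap}]
We follow $\mu_2(B)$. The argument for $\mu_1(\tB)$ is identical.

Before restriction, the increment of $B$ in one step is
$$
 \Delta=-\overline{K^\circ}\circ pp^*-K^\circ\circ\overline{pp^*}+ww^*-\diag(|w_i|^2),\qquad w_i=|p_i|^2 .
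$$
For $\tB$, omit the bars and take $w_i=p_i^2$. We have $\EE_rww^*=M^{-1}BD^{-2}B$. So (\ref{rows})--(\ref{Gamma}) give, in operator norm,
\begin{equation}\label{Bdrift}
 r\,\EE_r\Delta=-2(1-2d)B+B^2/d+O(d\eps).
\end{equation}
The matrix $K^\circ\circ pp^*=\diag(p)K^\circ\diag(\bar p)$ has square at most $2d\eps^2\diag(|p_i|^2)$, and likewise with bars. Also $(ww^*)^2\le2d\eps^2ww^*$. Hence
\begin{equation}\label{Bnoise}
 \|\Delta\|\le Cd\eps^2,\qquad\|\EE_r\Delta^2\|\le Cd^2\eps^2/r .
\end{equation}

Consider $s\le\lceil\eps^{1/3}r\rceil$ consecutive steps from level $r$, all taken from regular levels, and put $\theta=s/r$. Unadorned symbols refer to level $r$. Let $\Pi_t$ be the coordinate projection onto $U_t$, and $\Pi=\Pi_{r-s}$. By (\ref{Bnoise}), the martingale part of the accumulated increments is $O^*(d\eps)$. So $B_t=\Pi_tB\Pi_t+O(d\eps^{1/3})$ during these steps. Substitute this into (\ref{Bdrift}) and use $B\Pi_tB\le B^2$. We find
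\begin{equation}\label{block}
 B_{r-s}\le\Pi f(B)\Pi+O^*(d\eps^{2/3}),\qquad f(x)=x-2\theta(1-2d)x+\theta x^2/d .
\end{equation}
On $[-2d,2d]$ the function $f$ is increasing and $|f(x)|\le2|x|$. Let $A$ be the positive part of $f(B)$. Then $A_{yy}\le|Ae_y|\le2|Be_y|\le Cd\eps$.

Next we account for the restriction. The matrix $\Pi A\Pi$ has the same eigenvalues as
$$
 A^{1/2}\Pi A^{1/2}=A-\sum_{t=r-s+1}^rA^{1/2}e_{y_t}e_{y_t}^*A^{1/2}.
$$
Each summand has norm at most $Cd\eps$ and conditional second moment at most $Cd^2\eps/M$. Its conditional mean is $A^{1/2}\Pi_tA^{1/2}/M_t\ge A^{1/2}\Pi A^{1/2}/M$. Since $s/M=\theta d$, Proposition \ref{freedman} gives
$$
 (1+\theta d)A^{1/2}\Pi A^{1/2}\le A+O^*(d\eps^{2/3}).
$$
Combine this with (\ref{block}) and with
$$
 d_{r-s}(1-d_{r-s})=d(1-d)\bigl(1-\theta+2\theta d+O(\theta^2)\bigr).
$$
For $\nu_r=\max(\mu_2(B_r),0)/(d_r(1-d_r))$, the result is
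\begin{equation}\label{logistic}
 \nu_{r-s}\le\nu_r-\theta(1-d)\nu_r(1-\nu_r)+O^*(\eps^{2/3}).
\end{equation}

Starting from $n$, divide the levels into blocks of length $\lceil\eps_r^{1/3}r\rceil$. If $\nu_r\le1-c/2$, then over a full block (\ref{logistic}) gives $\nu_{r-s}\le(1-\theta\kappa/2)\nu_r+\theta\,O^*(\eps_r^{1/3})$. By (H2), $\nu_n\le1-c$, and $\eps_r$ does not decrease as $r$ decreases. Induction over the blocks therefore yields
$$
 \nu_r\le(1-c)(r/n)^{\kappa/4}+O^*(\eps_r^{1/3})
$$
at their endpoints. One more use of (\ref{logistic}) covers the levels inside a block. Since $0.49/3>1/7$, we conclude that $\nu_r\le\min(1-c/2,\,C\eta_r)$.

Finally, $B+D^2$ and $\tB+D^2$ are positive semidefinite by the Schur product theorem. So the eigenvalues of $B$ and $\tB$ are at least $-2d^2$. With (H3) in place of (H2), this proves the bound on $\|\tB\|$. For $B$, (\ref{rows}) shows that up to an error $O(d\eps)$ it is the direct sum of $d(1-d)J/M$ and its compression to the vectors of sum zero. As $\nu_r\le1-c/2$, the top eigenvalue of that compression is at most $d(1-d)\nu_r+O(d\eps)$. The claim follows.
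\end{proof}

\begin{proof}[Proof of Claim \ref{fourth}]
Fix $i$. For $l\ne i$ put $z_l=K_{il}$ and $w_l=p_i\bar p_l$, and let $Y=\sum_l|z_l|^4=|Be_i|^2$. Restriction only decreases this sum. So $Y'\le Y+\Delta_1+\Delta_2+\Delta_3$, where
\begin{gather*}
 \Delta_1=-4\re\sum_l|z_l|^2\bar z_lw_l,\qquad
 \Delta_2=\sum_l\bigl(4|z_l|^2|w_l|^2+2\re\bar z_l^2w_l^2\bigr),\\
 \Delta_3=\sum_l\bigl(|w_l|^4-4|w_l|^2\re\bar z_lw_l\bigr).
\end{gather*}

We first compute the means. Since $\sum_l|z_l|^6\le2d^5\eps^4$, (\ref{pmean}), (\ref{Gamma}) and Cauchy--Schwarz give
$$
 r\,\EE_r\Delta_1\le-4(1-Cd)Y+Cd^3\eps^3 .
$$
By Claim \ref{gap} and (\ref{rows}), $(B^3)_{ii}=\langle Be_i,B\,Be_i\rangle\le(1+C\eps)d^3/M+Cd\eta Y$. Therefore
$$
 \EE_r\sum_l|z_l|^2|w_l|^2=\frac{1+O(\eps)}{Md^2}(B^3)_{ii}\le(1+C\eps)\frac{d^3}{r^2}+\frac{C\eta Y}r .
$$
If $\beta=1$, then $\Delta_2$ is six times this sum. If $\beta=2$, then
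$$
 \Bigl|\EE_r\sum_l\bar z_l^2w_l^2\Bigr|=M^{-1}\bigl|(\tB D^{-2}\tB^2)_{ii}\bigr|\le C\eta Y/r
$$
by Claim \ref{gap}. In both cases $r\,\EE_r\Delta_2\le2g_2d^3/r+C\eta Y+Cd^3\eps^3$. Lastly, (\ref{pbounds}) and $\sum_l|p_l||z_l|\le\sqrt{2d}$ give $|\Delta_3|\le C|p_i|^2d^2\eps^3$. Hence $r\,\EE_r|\Delta_3|\le Cd^3\eps^3$.

For the fluctuations, $|\Delta_1|\le Cd^3\eps^3$, and the bound on $\|\EE_rpp^*\|$ in (\ref{pbounds}) gives
$$
 \EE_r\Delta_1^2\le Cd\eps^2\cdot\frac1r\sum_l|z_l|^6\le\frac{Cd^6\eps^6}r .
$$
The same two bounds hold for $\Delta_2+\Delta_3$, because $|\Delta_2|+|\Delta_3|\le C|p_i|^2d^2\eps^2$.

Now put $h_r=rd^{-3}Y=M^3Y/r^2$. Passing to level $r-1$ multiplies the factor $M^3/r^2$ by at most $1+2/r+Cr^{-2}$. Collecting the estimates,
$$
 h_{r-1}-g_2\le\Bigl(1-\frac2r+\frac{C\eta_r}r\Bigr)(h_r-g_2)+\frac{C\eta_r}r+C\eps_r^3+\zeta_r ,
$$
with martingale differences satisfying $|\zeta_r|\le Cr\eps_r^3$ and $\EE_r\zeta_r^2\le Cr\eps_r^6$. By (\ref{summable}), the product of the deterministic factors from level $s$ down to level $r$ is at most $C(r/s)^2$.

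Iterate from level $n$. The initial value contributes at most $C(r/n)^2nN^{-2c}\le Cr\eps_r^3$ by (H1). The deterministic errors contribute at most
$$
 C\sum_{s>r}(r/s)^2(\eta_s/s+\eps_s^3)\le C\eta_r+Cr\eps_r^3 .
$$
The weighted martingale has $R+\sigma\le Cr\eps_r^3$ in Proposition \ref{freedman}, so it is $O^*(r\eps_r^3)$. This proves the claim.
\end{proof}

\section{Fourier, Hadamard and Paley minors}

It remains only to verify (H1)--(H3) in each example.

\begin{proof}[Proof of Theorem \ref{examples}]
For (i), let $h_1,\dots,h_N$ be the columns of $H$, and let $\Omega$ be the random set of $n$ selected columns. Put $P=\sum_{k\in\Omega}h_kh_k^*$. If $S$ is the set of selected rows, the squared singular values of the submatrix are the $n$ largest eigenvalues of $P_S$.

We have $P_{ii}=\gamma$. For $i\ne j$, $P_{ij}$ is a sum of $n$ samples without replacement from the numbers $H_{ik}\bar H_{jk}$, which add up to zero. Thus $\EE P_{ij}=0$, and
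$$
 \EE B=\frac{\gamma(1-\gamma)}{N-1}(J-I),\qquad
 \EE\tB=\frac{\gamma(1-\gamma)N}{N-1}\Bigl((H\circ H)(H\circ H)^*-\frac IN\Bigr).
$$
For any matrix $A$, $\|A\circ h_kh_k^*\|=\|A\|/N$. Exchanging one element of $\Omega$ therefore changes $B$ and $\tB$ by at most $4/N$ in norm, and each $P_{ij}$ by at most $2/N$. The same bounds hold for the increments of the Doob martingales obtained by revealing $\Omega$ one element at a time. By Proposition \ref{freedman}, all these quantities lie within $O^*(N^{-1/2})$ of their means outside a negligible event. There (H1)--(H3) hold with a smaller $c$.

Theorem \ref{main} holds along every admissible sequence, hence uniformly over admissible $P$, and we may integrate over $\Omega$. For the Fourier matrix, $(H\circ H)(H\circ H)^*$ has entries $N^{-1}\one\{2i\equiv2j\}$, so its norm is at most $2/N$.

For (ii), an equiangular tight frame has $P_{ii}=\gamma$ and $B=\gamma(1-\gamma)(J-I)/(N-1)$, so (H1) and (H2) hold. For the quadratic residues, $n=(N-1)/2$ and
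$$
 P_{ij}=\frac1{2N}\Bigl(\Bigl(\frac{i-j}N\Bigr)\mathfrak g-1\Bigr)\qquad(i\ne j),
$$
where the inner bracket is the Legendre symbol and the Gauss sum satisfies $\mathfrak g^2=(-1)^{(N-1)/2}N$. Hence (H1) holds, and $B=J/(4N)+O(N^{-1/2})$ in norm, which gives (H2). If $N\equiv1\pmod4$, then $P$ is real. If $N\equiv3\pmod4$, then $\tB=-J/(4N)+O(N^{-1/2})$, so $\mu_1(\tB)\to0$.
\end{proof}

\section{From the minor to the diffusion}

The approximation (\ref{sample}) controls spectral weights as well as eigenvalues, and Krein's theory converts this into information about the tridiagonal form.

A \emph{string} is a nondecreasing right-continuous function $\Sigma:[0,\infty)\to[0,\infty]$. It is regarded as a mass distribution that is free at $0$ and tied at the point where $\Sigma$ becomes infinite. Its \emph{characteristic function} $\psi(t)$, $t>0$, is the value at $(0,0)$ of the Green function of $t-\frac{d}{d\Sigma}\frac{d}{dx}$.

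\begin{proposition}[Krein and Kasahara; see \cite{Ka,KW}]\label{krein}
The map $\Sigma\mapsto\psi$ is a homeomorphism onto its image, when strings converge at continuity points and characteristic functions converge pointwise on $t>0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{diffusion}]
Substitute $f_k=(-1)^k\sqrt{\pi_k}\,\phi_k$, with $\phi_{m'+1}=0$. Then
$$
 \langle f,(\mathcal L\mathcal L^T+t/m)f\rangle=\sum_{k\le m'} x_k^2\pi_k(\phi_k-\phi_{k+1})^2+t\sum_{k\le m'}\frac{\pi_k}m\phi_k^2 ,
$$
which is the quadratic form of the string $\Sigma_N$. In the notation of the proof of Theorem \ref{main}, its characteristic function is therefore
$$
 \psi_N(t)=\bigl[(M_0P_S+t/m)^{-1}\bigr]_{ii}=\langle R_i,(I+tT)^{-1}R_i\rangle .
$$

We may take $i$ to be the last index drawn, so that $i\in S'$ for every $s$. Then $|R_i|^2=1/D_{a+1}$ is tight. Replacing $T$ by $T_s$ changes $\psi_N(t)$ by at most $t|R_i|^2\|T-T_s\|$, and turns it into a diagonal entry of $(ZZ^*+t/s)^{-1}$. As $N\to\infty$, this entry converges in law, as a function of $t$, to the characteristic function of the string $\Sigma^{(s)}$ built in the same way from $GG^*$. Here $G$ is an $s\times(s+a)$ Gaussian matrix, and $s$ replaces $m$. By (\ref{sample}) and Proposition \ref{krein}, it suffices to show that $\Sigma^{(s)}\Rightarrow\Sigma$.

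In the Gaussian case the bidiagonal entries are independent, with $\sqrt\beta\,x_k\sim\chi_{\beta(s+a-k+1)}$ and $\sqrt\beta\,z_k\sim\chi_{\beta(s-k)}$ \cite{DE}. So $\log(x_k/z_k)^2$ has mean $(a+1)/(s-k)$ and variance $4/(\beta(s-k))$, up to errors $O((s-k)^{-2})$. Take $k=1+\lfloor s(1-e^{-x})\rfloor$. The invariance principle, as in \cite[Lemma 5]{RR}, gives
$$
 x_k^2/s\to e^{-x},\qquad\log\pi_k\Rightarrow(a+1)x+\tfrac2{\sqrt\beta}b(x),
$$
locally uniformly in $x\ge0$. Hence, jointly and locally uniformly,
$$
 \sum_{j<k}\frac1{x_j^2\pi_j}\Rightarrow\mathfrak m[0,x],\qquad\frac1s\sum_{j\le k}\pi_j\Rightarrow\mathfrak s[0,x].
$$
Both limits are continuous and strictly increasing, and $\mathfrak s[0,\infty)=\infty$ because $a\ge0$. It follows that $\Sigma^{(s)}\Rightarrow\Sigma$.
\end{proof}

\end{document}
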